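\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,times}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\LK{L\'evy-Khintchine}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\cc{\mathcal{C}}
\def\DD{\mathcal{D}}
\def\GG{\mathcal{G}}
\def\LL{\mathcal{L}}
\def\SS{\mathcal{S}}
\def\eps{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The critical window of the Anderson transition\\ for heavy-tailed \LK\ random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider real symmetric \LK\ random matrices whose L\'evy measure is $\alpha$-stable with $0<\alpha<1$. Their limiting operator on the Poisson weighted infinite tree has a mobility edge $E_c$. We determine how the individual eigenvectors of the $n\times n$ matrix pass through this edge.

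The transition takes place in a window of width $(\log n)^{-2}$. Apart from a vanishing fraction, the eigenvectors with eigenvalue $E_c-\tau/(\log n)^2$ are spread over exactly $n^{D(\tau)+o(1)}$ coordinates, where $D(\tau)=0$ for $\tau\le\tau_c$ and $D(\tau)=1-\sqrt{\tau_c/\tau}$ for $\tau>\tau_c$. The constant $\tau_c>0$ is explicit. Thus eigenvectors at the mobility edge are localized, localization extends a distance $\tau_c/(\log n)^2$ into the delocalized phase, and every fractal dimension between $0$ and $1$ occurs in the window.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies the eigenvectors of heavy-tailed random matrices at the energy where they change from extended to localized. The matrices belong to the class of \LK\ ensembles of \cite{Jung}, which have i.i.d.\ entries up to symmetry and row sums converging to an infinitely divisible law. When that law has no Gaussian component, the associated weighted graphs converge locally to a Poisson weighted infinite tree (PWIT), and the limiting spectral distribution is the expected spectral measure at its root \cite{BCC,Jung}. For stable laws the limiting distribution was first obtained rigorously in \cite{BAG}.

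The stable case is of special interest because it has an Anderson transition. This was predicted by Cizeau and Bouchaud \cite{CB}, and Tarquini, Biroli and Tarzia \cite{TBT} gave a closed equation for the mobility edge $E_c$ when $\alpha<1$. Partial localization at large energies and partial delocalization at small energies were proved in \cite{BG13,BG17}, and complete delocalization at small energies in \cite{ALY}. Aggarwal, Bordenave and Lopatto \cite{ABL} then established the transition. They proved delocalization wherever the criterion of \cite{TBT} predicts it, localization beyond the largest root of the equation, and uniqueness of the root for $\alpha$ near $0$ or $1$. Mobility edges have since been found on the Bethe lattice \cite{AL} and on random regular graphs \cite{LL}; see also \cite{ADK} for Erd\H os-R\'enyi graphs of growing degree.

The results of \cite{ABL} concern a fixed noncritical energy. They rest on local weak convergence, so $n$ tends to infinity before the spectral resolution tends to zero. They do not say what happens at $E_c$, or how large $n$ must be for the delocalized phase to appear. The second question is raised in \cite{TBT}, where simulations show a crossover size which diverges very quickly at $E_c$. It is conjectured there to have the form $\exp\{c/(E_c-E)^{\nu}\}$. For the Anderson model on trees and random regular graphs, the physics literature predicts $\nu=1/2$ and a critical point of localized character \cite{Z,MF,TM}; see \cite{BVT} for a review. An essential singularity of this type was proved for the $\mathbb H^{2|2}$ model on a tree in \cite{PW}.

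Here we answer both questions for the eigenvectors of the finite matrix, for every $\alpha\in(0,1)$. The proof works directly with the $n\times n$ resolvent, at distances as small as $n^{-1+\delta}$ from the real axis.

Fix $\alpha\in(0,1)$ and put $a=\alpha/2$. Let $(X_{jk})_{j<k}$ be i.i.d.\ real variables with a symmetric law which, outside a compact set, has a density
\be\label{density}
\tfrac{\alpha}{2}|x|^{-1-\alpha}\bigl(1+O(|x|^{-\kappa_0})\bigr)\qquad\text{for some }\kappa_0>0 .
\ee
Pareto, Student and stable laws qualify after scaling. Put $X_{kj}=X_{jk}$, $X_{jj}=0$ and
$$\cc_n=(n^{-1/\alpha}X_{jk})_{j,k\le n}.$$
This is a \LK\ ensemble with characteristics $(0,0,\frac\alpha2|x|^{-1-\alpha}dx)$.

\subsection{Main results}

We first recall the equation for the mobility edge. Let $\SS$ be the closed sector $|\arg Y|\le\pi a/2$. For $E>0$ and $Y\in\SS$, let $V_Y$ be the shifted $a$-stable real variable with
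$$\E e^{itV_Y}=\exp\{itE-\Gamma(1-a)t^aY\},\qquad t\ge0 .$$
The map $\Phi(Y)=\E(-iV_Y)^{-a}$ has a unique fixed point $Y_*=Y_*(E)$ in $\SS$ (Lemma \ref{fixed}). We write $V=V_{Y_*}$, $f_E$ for its density, and
$$\ell_\pm=\E\bigl[|V|^{-\alpha};\pm V>0\bigr].$$
For $a<\Re s<1-a$ define the beta values $A_s=\mathrm B(s-a,2a)$ and $B_s=\mathrm B(s-a,1-s-a)$, and set
\be\label{matrix}
\mathsf K(E,s)=a\begin{pmatrix}B_s\ell_+&A_s\ell_++A_{1-s}\ell_-\\ A_{1-s}\ell_++A_s\ell_-&B_s\ell_-\end{pmatrix}.
\ee
Let $\rho(E,s)$ be its Perron eigenvalue for real $s$, continued analytically near $s=1/2$. The equation of \cite{TBT,ABL} is $\rho(E,1/2)=1$.

\begin{prop}[The mobility edge is nondegenerate]\label{edge}
The equation $\rho(E,1/2)=1$ has a largest positive solution $E_c$. Near $(E_c,1/2)$ the function $\rho$ is analytic and invariant under $s\mapsto1-s$, and at this point $\partial_E\rho<0<\partial_s^2\rho$.
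\end{prop}

We may therefore define
\be\label{tauc}
\tau_c:=\frac{\pi^2}{2}\,\frac{\partial_s^2\rho}{|\partial_E\rho|}\Big|_{(E_c,1/2)},\qquad
D(\tau):=\begin{cases}0&\text{if }\tau\le\tau_c,\\ 1-\sqrt{\tau_c/\tau}&\text{if }\tau>\tau_c.\end{cases}
\ee
Energies are measured by $\tau(E):=(E_c-E)(\log n)^2$. For a unit vector $u$, let
$$Q_u(k):=\max_{|J|\le k}\sum_{j\in J}u(j)^2$$
be the largest mass that $k$ coordinates can carry. Fix any orthonormal eigenbasis of $\cc_n$.

\begin{thm}[Eigenvectors in the critical window]\label{main}
For all $\tau_0,\delta>0$ there is $c>0$ such that, for large $n$, the following holds with probability at least $1-n^{-c}$. All but at most $n^{1-c}$ of the eigenpairs $(\lambda,u)$ of $\cc_n$ with $|\tau(\lambda)|\le\tau_0$ satisfy
\be\label{mainbound}
Q_u\bigl(n^{D-\delta}\bigr)\le n^{-c}\quad\text{and}\quad Q_u\bigl(n^{D+\delta}\bigr)\ge1-n^{-c},\qquad D=D(\tau(\lambda)).
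\ee
Moreover, for fixed $\tau_1<\tau_2$, the number of eigenvalues with $\tau(\lambda)\in[\tau_1,\tau_2]$, divided by $n/(\log n)^2$, converges in probability to $(\tau_2-\tau_1)f_{E_c}(0)>0$.
\end{thm}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Put $N_*(E)=\exp\sqrt{\tau_c/(E_c-E)}$ for $E<E_c$. The theorem says that an eigenvector in the window occupies $n^{o(1)}\max\{1,n/N_*(E)\}$ coordinates. So $N_*(E)$ is the crossover size for eigenvectors. It has the form conjectured in \cite{TBT}, with $\nu=1/2$ and $c=\sqrt{\tau_c}$.
\item At $E_c$ the eigenvectors occupy $n^{o(1)}$ coordinates. This remains true down to $E_c-\tau_c/(\log n)^2$, although the limiting operator is delocalized at these energies.
\item By symmetry the same holds at $-E_c$. We do not remove the exceptional eigenvectors, and we make no claim about local eigenvalue statistics.
\end{enumerate}

Theorem \ref{main} follows from two bounds on $G=(\cc_n-E-i\eta)^{-1}$. Write
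$$L:=\log n,\qquad b=b(E):=1-D(\tau(E)).$$

\begin{thm}[Local density of states]\label{resolvent}
Fix $\tau_0>0$ and a sufficiently small $\delta>0$. There are $c,C>0$ such that, for large $n$ and $|\tau(E)|\le\tau_0$,
\begin{enumerate}
\item[(i)] $\E(\Im G_{11})^{1/2}\le L^C\eta^{1/2}$ \ if \ $n^{-b+\delta}\le\eta\le n^{-\delta}$;
\item[(ii)] $\E\bigl[\Im G_{11};\,\Im G_{11}>n^{b+3\delta}\bigr]\le n^{-c}$ \ if \ $\eta=n^{-1+\delta}$.
\end{enumerate}
\end{thm}

Let us explain where \eqref{tauc} comes from. Along a path, the self-energy is transformed by random M\"obius maps. This gives a branching random walk in the hyperbolic plane with mean growth rate $\rho(E,1/2)$. If a typical vertex has imaginary part $\eps$, the walk is killed at distance $\log(1/\eps)$ from the origin. The growth rate then becomes $\rho(E,1/2+it)$ with $t=\pi/\log(1/\eps)$. Setting this equal to $1$ gives $\eps=1/N_*(E)$, and in a finite matrix this scale competes with the level spacing $1/n$.

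This picture, including the complex exponent, is that of \cite{Z,MF,TM}, and it resembles the cutoff correction for traveling fronts \cite{BD}. Our proof also uses ideas from elsewhere: the fractional moment method \cite{AM}, the counting of resonant paths \cite{AW,ABL}, hyperbolic geometry for the recursion \cite{FHS}, and the correspondence between Cauchy laws and points of the half-plane \cite{Letac}.

The paper proceeds as follows. Section \ref{sec:transfer} constructs eigenfunctions of the transfer operator on the half-plane. Section \ref{sec:row} analyzes the addition of one row and proves a local law. In Section \ref{sec:upper} a subharmonic comparison gives part (i) of Theorem \ref{resolvent}. In Section \ref{sec:lower} we plant long paths and improve the Ward identity, which gives part (ii). Theorem \ref{main} is proved in Section \ref{sec:proofs}. The appendix lists some resolvent identities and contains the proof of Proposition \ref{edge}.

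Throughout, $c$ and $C$ are positive constants that may change from line to line and may depend on $\alpha,\tau_0,\delta$ and the law of $X_{12}$. We take $n$ large. An event is {\it overwhelming} if its complement has probability $O(n^{-k})$ for every $k$.

\section{The transfer operator on the half-plane}\label{sec:transfer}

\begin{lem}[The real fixed point]\label{fixed}
For $E>0$ the map $\Phi:\SS\to\SS$ is bounded and Lipschitz, locally uniformly in $E$. It has a unique fixed point $Y_*$, which lies in the interior of $\SS$ and is analytic in $E$. For all $Y\in\SS$,
\be\label{stability}
|Y-Y_*|\le|Y-\Phi(Y)| .
\ee
The density $f_E$ is bounded, continuous and everywhere positive.
\end{lem}

\begin{proof}
If $0<q<1$ and $U$ is either $V_Y$ with $Y\ne0$ or a random variable with $\Im U\ge\eta>0$, then
\be\label{gamma}
\E(-iU)^{-q}=\frac1{\Gamma(q)}\int_0^\infty t^{q-1}\,\E e^{itU}\,dt .
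\ee
Rotating the contour gives
\be\label{phi}
\Phi(Y)=\frac{(-iE)^{-a}}{\Gamma(1+a)}\,\phi(x),\qquad x=\Gamma(1-a)(-iE)^{-a}Y,\qquad \phi(x)=\int_0^\infty e^{-u^{1/a}-xu}\,du .
\ee
Since $0\le\arg x\le\pi a$, the map $\Phi$ is bounded and Lipschitz, and Brouwer's theorem provides a fixed point. By \eqref{gamma},
\be\label{Phiprime}
-\Phi'(Y)=\frac{\Gamma(1-a)\Gamma(2a)}{\Gamma(a)}\,\E(-iV_Y)^{-2a}.
\ee
This has positive real part because $2a<1$. As $\SS$ is convex, \eqref{stability} and uniqueness follow.

If $Y=0$ or $\arg Y=-\pi a/2$, then $V_Y>0$ and $\arg\Phi(Y)=\pi a/2$. If $\arg Y=\pi a/2$, then $V_Y$ takes negative values and $\arg\Phi(Y)<\pi a/2$. So $Y_*$ is an interior point, which means that $V$ is a two-sided stable variable. Analyticity follows from the implicit function theorem.
\end{proof}

For $w\in\C_+$ write $y=\Im w$, $\theta=\arg w$ and $r=\log(1/\sin\theta)$. We call a function on $\C_+$ {\it homogeneous} if it is homogeneous of degree $-a$. The basic examples are
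$$H_s(w):=y^s|w|^{-a-s}=|w|^{-a}e^{-sr}.$$
Let $\Lambda(d\xi)=a\xi^{-1-a}d\xi$ on $(0,\infty)$. This is the intensity of the squared conductances of the PWIT. Define
$$KF(w):=\int\E\,F(V-\xi/w)\,\Lambda(d\xi),\qquad \LL F:=y^3\Delta(F/y).$$
For homogeneous $F$ and real $v\neq0$, scaling gives
\be\label{scaling}
\int F(v-\xi/w)\,\Lambda(d\xi)=|v|^{-\alpha}\int F(\sgn v-\xi/w)\,\Lambda(d\xi).
\ee
Hence $KF$ depends on the law of $V$ only through $\ell_\pm$, and it does so linearly.

Fix $s_0$ with $\max\{a,\frac12-a\}<s_0<\frac12$, and put $\gamma=\frac12-s_0$.

\begin{lem}[Eigenfunctions]\label{eigen}
For $E$ near $E_c$ and small $t>0$ there are real homogeneous functions $F_*$ and $\Psi_t$ with
\begin{align*}
KF_*&=\rho(E,s_0)F_*,& -y^2\Delta F_*&=s_0(1-s_0)F_*,\\
K\Psi_t&=\rho(E,\tfrac12+it)\Psi_t,& -y^2\Delta\Psi_t&=(\tfrac14+t^2)\Psi_t .
\end{align*}
Both $F_*$ and $\LL F_*$ lie between $cH_{s_0}$ and $CH_{s_0}$. Moreover, for some constant $R_0\ge1$,
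\begin{enumerate}
\item[(a)] $|\Psi_t|+|\LL\Psi_t|\le Ct^{-1}H_{1/2}$ everywhere;
\item[(b)] $\min\{\Psi_t,\LL\Psi_t\}\ge cH_{1/2}$ where $r\le\pi/t-R_0$;
\item[(c)] $\Psi_t<0$ where $\pi/t+R_0\le r\le2\pi/t-R_0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $u\in\R$ let $P_u(w)=y/|w-u|^2$. Differentiation gives
\be\label{LP}
y^2\Delta P_u^s=s(s-1)P_u^s,\qquad \LL P_u^s=\Bigl((1-s)(2-s)+\frac{4sy^2}{|w-u|^2}\Bigr)P_u^s .
\ee
The functions $F_s^\pm=\int_0^\infty P_{\pm u}^s\,u^{s-a-1}du$ are homogeneous. From $P_u(v-\xi/w)=\xi(v-u)^{-2}P_{\xi/(v-u)}(w)$ we get
$$KP_u^s=a\,\E\bigl[|V-u|^{-s-a}F_s^{\sgn(V-u)}\bigr].$$
Integrating in $u$ produces beta integrals, and shows that $K$ acts on the span of $F_s^+,F_s^-$ by the matrix \eqref{matrix}. Let $(c_+(s),c_-(s))$ be the eigenvector for $\rho(E,s)$ with $c_++c_-=1$, and put $F_s=c_+F_s^++c_-F_s^-$. We take
$$F_*=F_{s_0},\qquad \Psi_t=\Re F_{1/2+it}.$$
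The matrix $\mathsf K(E,\frac12+it)$ is Hermitian, so $\rho(E,\frac12+it)$ is real and the four equations hold. The bounds on $F_*$ and $\LL F_*$ follow from \eqref{LP} and $2s_0<1$.

Now let $s=\frac12+it$ and $|w|=1$, so that $F_s^+=y^s\int_0^\infty|w-u|^{-2s}u^{s-a-1}du$. The integral is $O(1)$ if $\Re w\le1/2$. Otherwise, up to errors $O(1)$, we may restrict it to $|u-\Re w|<1/4$ and replace $u^{s-a-1}$ by $1$. It therefore equals $2\int_y^1u^{-2s}du+O(1)$. Treating $F_s^-$ in the same way, and using $c_\pm(s)=c_\pm(\frac12)+O(t)$, we obtain
$$F_{1/2+it}=H_{1/2}\Bigl(2c_\pm(\tfrac12)\frac{\sin tr}{t}+O(1)\Bigr)\qquad\text{for }\pm\Re w\ge0 .$$
The last term in \eqref{LP} contributes $O(H_{1/2})$, so $\LL F_{1/2+it}=\frac34F_{1/2+it}+O(H_{1/2})$. If $R_0$ is large, this proves (a), (c), and (b) for $r\ge R_0$. For $r\le R_0$, (b) follows by continuity from $t=0$, where $F_{1/2}$ and $\LL F_{1/2}$ are positive by \eqref{LP}.
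\end{proof}

Finally, Proposition \ref{edge} and Taylor's formula give, for $|\tau(E)|\le\tau_0$ and $b'$ in a compact subset of $(0,\infty)$,
\be\label{taylor}
\rho\Bigl(E,\frac12+\frac{i\pi}{b'L}\Bigr)=1+\frac{|\partial_E\rho(E_c,\frac12)|}{L^2}\Bigl(\tau(E)-\frac{\tau_c}{b'^2}\Bigr)+O(L^{-4}).
\ee

\section{Adding one row}\label{sec:row}

From now on $z=E+i\eta$ with $|\tau(E)|\le\tau_0$ and $n^{-1+\delta}\le\eta\le n^{-\delta}$. The letter $N$ denotes an integer with $|N-n|\le L^5$, and the {\it $N$-matrix} is $(n^{-1/\alpha}X_{jk})_{j,k\le N}$.

Let $G$ be the resolvent at $z$ of a real symmetric $N\times N$ matrix. We attach four statistics to it:
$$Y=\frac1n\sum_j(-iG_{jj})^a,\quad M=\frac1n\sum_j|G_{jj}|^a,\quad \eps^a=\eta^a+\frac1n\sum_j(\Im G_{jj})^a,\quad \Sigma^\alpha=\frac1{n^2}\sum_{j,l}|G_{jl}|^\alpha .$$
Note that $Y\in\SS$ and $cM\le\Re Y\le|Y|\le M$. A superscript $(l)$ indicates that row and column $l$ have been removed. By \eqref{ward}, \eqref{minor} and Jensen's inequality,
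\begin{gather}
\frac1n\sum_l|G_{jl}|^\alpha\le C\Bigl(\frac{|G_{jj}|}{n\eta}\Bigr)^a,\qquad \Sigma^\alpha\le\frac{CM}{(n\eta)^a},\label{ward2}\\
|Y-Y^{(l)}|+|M-M^{(l)}|\le d_n:=C(n\eta)^{-a}.\label{dn}
\end{gather}

Let $h\in\R^N$ be a new row, with i.i.d.\ entries distributed as $n^{-1/\alpha}X_{12}$. We write $\P_h,\E_h$ when only $h$ is random. Put
$$W=z+h^TGh,\qquad W_0=z+\sum_jh_j^2G_{jj},\qquad T=\sum_{j\ne l}|h_jh_lG_{jl}|,\qquad p_j=h_j^2|G_{jj}| .$$
The new diagonal entry of the enlarged resolvent is $-1/W$. Also $|W-W_0|\le T$.

\begin{lem}[Tail bounds]\label{tails}
For $v\in\C^N$ let $\|v\|^\alpha=\frac1n\sum_j|v_j|^\alpha$. For all $u>0$,
\begin{enumerate}
\item[(a)] $\P_h(\sum_j|v_jh_j|>u)\le C(\|v\|/u)^\alpha$ \ and \ $\P_h(|v^Th|\ge\|v\|)\ge c$;
\item[(b)] $\P_h(\max_j|v_jh_j|<L^{-2/\alpha}\|v\|)\le e^{-cL^2}$, provided $\max_j|v_j|^\alpha\le nL^{-2}\|v\|^\alpha$;
\item[(c)] $\P_h(T>u)\le CL^2(\Sigma/u)^\alpha+C/n$.
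\end{enumerate}
\end{lem}

\begin{proof}
We have $c\min\{1,x^{-\alpha}\}\le\P(|X_{12}|\ge x)\le Cx^{-\alpha}$ for all $x>0$. The first bound in (a) follows by truncating each term at $u$ and using Markov's inequality, since $\alpha<1$. Independence gives (b), and also $\P_h(\max_j|v_jh_j|\ge\|v\|)\ge c$. L\'evy's inequality for symmetric variables then gives the second bound in (a).

For (c), we have $\max_j|h_j|\le n^{1/\alpha}$ with probability at least $1-C/n$, and
\be\label{trunc}
\E\bigl[|h_j|^\alpha;|h_j|\le n^{1/\alpha}\bigr]\le CL/n .
\ee
Now use $T^\alpha\le\sum_{j\neq l}|h_jh_lG_{jl}|^\alpha$.
\end{proof}

Since $\Im G$ is positive definite,
\be\label{triangle}
\sqrt{\Im W}\le\sqrt\eta+\sum_j|h_j|\sqrt{\Im G_{jj}},\qquad\text{so that}\qquad \P_h(\Im W>R\eps)\le CR^{-a}\quad(R\ge1).
\ee

\begin{lem}[Nondegeneracy]\label{Mlower}
There is a constant $M_0>0$ such that the $N$-matrix and all its minors of size $N-1$ satisfy $M\ge M_0$ with overwhelming probability.
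\end{lem}

\begin{proof}
If $M\le1$, Lemma \ref{tails} and \eqref{ward2} give $\E_h\min\{1,|W|^{-a}\}\ge c_1$ for a constant $c_1\in(0,1)$. By exchangeability and \eqref{dn}, for $x\le1$,
$$x\,\P(M\le x)\ge\tfrac12\E\bigl[\min\{1,|G_{11}|^a\};M^{(1)}\le x-d_n\bigr]\ge\tfrac{c_1}2\,\P(M\le x-2d_n).$$
So for $x\le c_1/4$, lowering $x$ by $2d_n$ at least halves $\P(M\le x)$. Hence $\P(M\le c_1/8)\le2^{-c/d_n}$. Take $M_0=c_1/16$.
\end{proof}

Let $\DD$ be the $\sigma$-field generated by the dyadic scales $\lfloor\log_2|h_j|\rfloor$, $j\le N$. It determines $T$ and each $p_j$ up to a factor $4$.

\begin{lem}[A conditional Wegner estimate]\label{wegner}
Suppose $M\ge M_0$, and fix $\beta\in(\frac12,1]$. On an overwhelming event in $\DD$,
$$\E_h\bigl[|W|^{-\beta}\,\big|\,\DD\bigr]\le L^C(1+\max_lp_l)^{-1/2}.$$
In particular $\E_h|W|^{-\beta}\le L^C$.
\end{lem}

\begin{proof}
Fix $l$, let $h'$ be $h$ without its $l$th entry, and put $W^{(l)}=z+h'^TG^{(l)}h'$. By \eqref{minor},
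$$W=W^{(l)}+G_{ll}\Bigl(h_l+\sum_{j\ne l}G_{lj}h_j/G_{ll}\Bigr)^2 .$$
In the variable $x=h_l|G_{ll}|^{1/2}$ we thus have $|W|=|x-\zeta_1||x-\zeta_2|$, where $|\zeta_1-\zeta_2|=2|W^{(l)}|^{1/2}$. With $d=\min_i|x-\Re\zeta_i|$, it follows that $|W|\ge\max\{\eta,\,d|W^{(l)}|^{1/2},\,d^2\}$. Therefore, for every interval $I$,
\be\label{twoints}
\int_\R|W|^{-\beta}dx\le CL\bigl(1+|W^{(l)}|^{-1/2}\bigr),\qquad \int_I|W|^{-1/2}dx\le C\log\bigl(2+|I|/\sqrt\eta\bigr).
\ee

By Lemma \ref{tails}(b) and \eqref{dn}, the following holds on an overwhelming event in $\DD$. We have $\max_lp_l\ge L^{-C}$, and for each $l$ there is $l'\ne l$ with $h_{l'}^2|G^{(l)}_{l'l'}|\ge L^{-C}$. Choose $l$, in a $\DD$-measurable way, so that $p_l$ is maximal up to a factor $4$, and then choose $l'$.

Given $\DD$ the entries of $h$ are independent. Resolvent entries are at most $1/\eta\le n$, so $h_l$ and $h_{l'}$ lie in the range where \eqref{density} applies. Their conditional laws are thus comparable to uniform laws on dyadic intervals. Integrate over $h_l$ with the first bound in \eqref{twoints}, and then over $h_{l'}$ with the second bound applied to $W^{(l)}$. The last claim follows since $|W|\ge\eta$.
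\end{proof}

Let $\mathcal Z$ be an independent standard Cauchy variable and put
$$\hat V:=\Re W_0+\mathcal Z\,\Im W_0 .$$
This real variable satisfies $\E e^{it\hat V}=\E e^{itW_0}$ for $t\ge0$.

\begin{lem}[The diagonal part]\label{diag}
Suppose $M\ge M_0$. Then $\E_h|W_0|^{-q}\le C_q$ for $0<q<1$, and the densities of $\hat V$ and $V_Y$ are bounded and differ by at most $n^{-c}$. The same holds if one term is deleted from the sum in $W_0$. Moreover,
\be\label{onerow}
\bigl|\E_h(-iW)^{-a}-\Phi(Y)\bigr|\le n^{-c}(1+M).
\ee
\end{lem}

\begin{proof}
On $\xi\ge Cn^{-1/a}$, the law of $h_1^2$ is $n^{-1}(1+O((n^{1/a}\xi)^{-\kappa_0/2}))\Lambda(d\xi)$. Since $1/a>2$, this gives
$$n\bigl(1-\E e^{iwh_1^2}\bigr)=\Gamma(1-a)(-iw)^a+O(n^{-c}|w|^a)\qquad\text{for }w\in\C_+,\ |w|\le n^2 .$$
Hence, for $0\le t\le L^2/\eta$,
$$\E_he^{itW_0}=\exp\bigl\{itz-\Gamma(1-a)t^a\bigl(Y+O(n^{-c}M)\bigr)\bigr\}.$$
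For larger $t$ we use $|e^{itW_0}|\le e^{-t\eta}$. As $\Re Y\ge cM$ and $\eta\le n^{-\delta}$, we get
$$\int_0^\infty(1+t^{q-1})\,\bigl|\E_he^{itW_0}-\E e^{itV_Y}\bigr|\,dt\le n^{-c}.$$
Fourier inversion gives the claim on densities. Formula \eqref{gamma} and $|w|^{-q}\le C_q\Re(-iw)^{-q}$ give the moment bound, and also \eqref{onerow} with $W_0$ in place of $W$. Deleting a term changes $Y$ by at most $\eta^{-a}/n$.

It remains to compare $W$ with $W_0$. Both have $2a$-th inverse moments at most $L^C$. The event $T>n^{-\delta/4}$ has probability at most $n^{-c}(1+M)$, so by H\"older's inequality it contributes at most $n^{-c}(1+M)$. On its complement there are two cases. If $|W|\ge n^{-\delta/8}$, then $(-iW_0)^{-a}=(1+O(n^{-\delta/8}))(-iW)^{-a}$. Otherwise $|W|,|W_0|\le2n^{-\delta/8}$, and the inverse moments bound the contribution by $n^{-c}$.
\end{proof}

\begin{prop}[Local law]\label{local}
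There is $c_0>0$ such that the $N$-matrix satisfies $|Y-Y_*|\le n^{-c_0}$ with overwhelming probability.
\end{prop}

\begin{proof}
We use the moment argument that is standard for local laws. Let $Z=Y-\Phi(Y)$. By exchangeability,
$$\E|Z|^{2k}=\E\Bigl[\Bigl(\frac Nn(-iG_{11})^a-\Phi(Y)\Bigr)Z^{k-1}\bar Z^k\Bigr].$$
Replace $Y$ by $Y^{(1)}$ on the right, using \eqref{dn} and the Lipschitz property of $\Phi$. Then integrate over the first row, using Lemmas \ref{Mlower} and \ref{wegner}, the bound \eqref{onerow}, and $M\le C(1+|Z|)$. With $x^{2k}=\E(|Z|+d_n)^{2k}$ we obtain
$$x^{2k}\le C_k\bigl(d_n^{2k}+n^{-c}(x^{2k}+x^{2k-1}+x^{2k-2})\bigr),$$
where $c$ does not depend on $k$. So $x\le C_kn^{-c/2}$ for every $k$, after decreasing $c$ if necessary. Conclude with Markov's inequality and \eqref{stability}.
\end{proof}

We call $G$ {\it regular} if $|Y-Y_*|\le n^{-c_0}$. Decreasing $M_0$ if needed, we then have $M_0\le M\le C$. For regular $G$ the density of $\hat V$ is uniformly within $n^{-c}$ of $f_E$, and so
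\be\label{ellhat}
\E\bigl[|\hat V|^{-\alpha};\pm\hat V>0\bigr]=\ell_\pm+O(n^{-c}).
\ee
This also holds with one term deleted from $W_0$. If in addition $\eps\le n^{-\delta/4}$, then $|\hat V-\Re W|\le n^{-c}$ with probability $1-n^{-c}$, by \eqref{triangle} and Lemma \ref{tails}(c). In that case
\be\label{kolm}
\sup_x|\P_h(\Re W\le x)-\P(V\le x)|\le n^{-c}.
\ee

\section{The fractional moment method}\label{sec:upper}

In this section we prove Theorem \ref{resolvent}(i). We build a positive test function whose mean contracts at rate $1/L^2$ when a row is added. Write
$$\nu(F):=\frac1n\sum_jF(-1/G_{jj}).$$
If $\theta_j=\arg G_{jj}$, then $H_s(-1/G_{jj})=|G_{jj}|^a\sin^s\theta_j$.

\begin{lem}[Weighted error bounds]\label{errors}
Let $G$ be regular, $s\in\{s_0,\frac12\}$ and $\beta\in(\frac12,1]$. Then
\begin{align}
\E_h\bigl[(\Im W)^s|W|^{-\beta}\bigr]&\le L^C\bigl(\eta^s+\nu(H_s)\bigr),\label{E1}\\
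\E_h\bigl[(\Im W)^s|W|^{-\beta};T>n^{-\delta/4}\bigr]&\le n^{-c}\bigl(\eta^s+\nu(H_s)\bigr).\label{E2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{triangle}, $(\Im W)^s\le\eta^s+\sum_j(p_j\sin\theta_j)^s$. Let $\mathcal B$ be the whole space in the case of \eqref{E1}, and the event $T>n^{-\delta/4}/4$ in the case of \eqref{E2}. By Lemma \ref{wegner} the left side is at most
$$L^C\,\E_h\Bigl[\Bigl(\eta^s+\sum_jp_j^s(1+p_j)^{-1/2}\sin^s\theta_j\Bigr)1_{\mathcal B}\Bigr]+n^{-2}.$$
Now $\P_h(p_j>u)\le C|G_{jj}|^au^{-a}/n$ for all $u>0$, and $a<s\le\frac12$. Hence
$$\E_h\bigl[p_j^s(1+p_j)^{(a-1)/2}\bigr]\le C|G_{jj}|^a/n,$$
which gives \eqref{E1}. For \eqref{E2}, split off from $T$ the terms containing $h_j$. Lemma \ref{tails} and \eqref{ward2} give $\P_h(\mathcal B)\le n^{-c}$ and $\P_h(\mathcal B\mid h_j)\le n^{-c}(1+p_j)^a$. Taking square roots, the latter probability is also at most $n^{-c/2}(1+p_j)^{a/2}$, and the same moment bound applies.
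\end{proof}

Assume now that $\eta\ge n^{-b+\delta}$. Put
$$t=\frac{\pi}{(b-\delta/3)L},\qquad \vartheta=n^{-\gamma(b-2\delta/3)},\qquad F=\Psi_t+\vartheta F_*,\qquad H=H_{1/2}+\vartheta H_{s_0}.$$
Note that $\vartheta\eta^{s_0}\le\eta^{1/2}$. Where $r\ge\pi/t-R_0$ we have $\vartheta H_{s_0}\ge n^cH_{1/2}$. So Lemma \ref{eigen} gives, on all of $\C_+$,
\be\label{Fprops}
cH\le F\le CLH,\qquad \LL F\ge0,\qquad \Delta F\le0 .
\ee
We also have
\be\label{super}
KF(w)\le(1-cL^{-2})F(w)+C\eta^{1/2}\qquad\text{if }\Im w\ge\eta .
\ee
Indeed $KF\le\rho(E,\frac12+it)F+C\vartheta H_{s_0}$, and $\rho(E,\frac12+it)\le1-cL^{-2}$ by \eqref{taylor}. If $r\le(b-5\delta/6)L$, then $\vartheta H_{s_0}\le n^{-c}H_{1/2}$. Otherwise $\sin\theta\le\eta$, so $|w|\ge1$ and $\vartheta H_{s_0}\le\vartheta\eta^{s_0}\le\eta^{1/2}$.

\begin{prop}[One-step contraction]\label{contract}
If $G$ is regular, then $\E_hF(W)\le(1-cL^{-2})\,\nu(F)+L^C\eta^{1/2}$.
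\end{prop}

\begin{proof}
We first remove the off-diagonal terms, using superharmonicity of $F$. Write $F=|w|^{-a}g(\theta)$. By \eqref{Fprops}, $g$ is positive and concave on $(0,\pi)$, and hence $|g'|\le g/\sin\theta$.

Condition on all the $|h_j|$, which fixes $W_0$ and $T$, and suppose that $\varrho:=T/|W_0|\le1/2$. Put $\theta_0=\arg W_0$ and $\zeta=W/W_0-1$, so that $|\zeta|\le\varrho$. Averaging over the signs of the $h_j$ gives $\E\zeta=0$ and $\E\Im W=\Im W_0$. The latter implies $\E|\Im\zeta|\le C\sin\theta_0$. Since
$$\arg W=\theta_0+\Im\zeta+O(\varrho|\Im\zeta|),$$
the tangent line to $g$ at $\theta_0$ shows that the average of $F(W)$ over the signs is at most $(1+C\varrho)F(W_0)$.

We apply this on the event that $T\le n^{-\delta/4}$ and $|W_0|\ge n^{-\delta/8}$. The event $T>n^{-\delta/4}$ is covered by \eqref{E2} with $\beta=a+s$. In the remaining case $|W|\le2n^{-\delta/8}$, so that $|W|^{-a-s}\le n^{-c}|W|^{-1}$ and \eqref{E1} applies. Together with \eqref{Fprops}, this gives
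\be\label{stepA}
\E_hF(W)\le(1+n^{-c})\,\E_hF(W_0)+n^{-c}\bigl(\nu(F)+\eta^{1/2}\bigr).
\ee

Next we use subharmonicity of $U=F/y$. Splitting $\Im W_0$ into its terms,
$$F(W_0)=\eta\,U(W_0)+\sum_j\Im(h_j^2G_{jj})\,U(W_0).$$
The first term has mean at most $CL\eta^{1/2}$, by \eqref{Fprops} and Lemma \ref{diag}. For $h_j\neq0$, the function $U(h_j^2G_{jj}+\cdot)$ is bounded and subharmonic on the closed half-plane. It is therefore at most the Poisson integral of its boundary values. Let $\hat V_j$ be the variable $\hat V$ with the $j$th term deleted. We obtain
$$\E_h\bigl[\Im(h_j^2G_{jj})\,U(W_0)\bigr]\le\E\,F(h_j^2G_{jj}+\hat V_j),$$
where $F$ is extended by $0$ to the real line.

As $\hat V_j$ has a bounded density and $s_0>a$, the event $p_j\le n^{-\delta}$ contributes at most $n^{-1-c}F(-1/G_{jj})$ to the right side. On its complement, the law of $h_j^2$ is at most $(1+n^{-c})\Lambda/n$. By \eqref{scaling} and \eqref{ellhat}, this part contributes at most $(1+n^{-c})KF(-1/G_{jj})/n$. Hence
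$$\E_hF(W_0)\le(1+n^{-c})\,\nu(KF)+n^{-c}\nu(F)+CL\eta^{1/2}.$$
Since $\Im(-1/G_{jj})\ge\eta$, the claim follows from \eqref{super} and \eqref{stepA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvent}(i)]
Let $x_N=\E F(-1/G_{11})$ for the $N$-matrix. Then $\E\nu(F)=(N/n)x_N$, and $F\le CL\eta^{-a}$ on $\{y\ge\eta\}$. Propositions \ref{local} and \ref{contract} give
$$x_{N+1}\le(1-cL^{-2})\,x_N+L^C\eta^{1/2}\qquad(N<n).$$
Iterating $\lfloor L^4\rfloor$ times yields $x_{n-1}\le L^C\eta^{1/2}$. So $\E\nu(H_{1/2})\le L^C\eta^{1/2}$ for the $(n-1)$-matrix. Finally $(\Im(-1/W))^{1/2}=(\Im W)^{1/2}|W|^{-1}$, and we apply \eqref{E1} with $s=\frac12$ and $\beta=1$.
\end{proof}

\section{From planted paths to delocalization}\label{sec:lower}

We now bound $\eps$ from below. The first proposition shows that $\eps$ and the typical off-diagonal entry $\Sigma$ cannot both be too small. The second shows that $\Sigma$ is much smaller than $\eps$.

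\begin{prop}[Counting paths]\label{paths}
Suppose $b<1$, and let $\eps_0=n^{-b-2\delta}$. With overwhelming probability, the $(n-1)$-matrix satisfies $\max\{\eps,\Sigma\}>\eps_0$.
\end{prop}

\begin{proof}
As $\eps\ge\eta$, we may assume $\eps_0\ge1/n$. Put $m=\lfloor L^4\rfloor$ and $c_1=\delta/20$. Call the $(n-1)$-matrix the {\it base}, and let $G$ be its resolvent. Let $\mathcal A$ be the event that $G$ is regular and $\max\{\eps,\Sigma\}\le\eps_0$. By Proposition \ref{local} it suffices to show that $\P(\mathcal A)\le n^Ce^{-cL^2}$.

We enlarge the base by $m$ new vertices, which we label $1,\dots,m$, and call the resulting matrix $\cc$. Let $h_k$ now denote the row joining the new vertex $k$ to the base. Put
$$W_k=z+h_k^TGh_k,\qquad x_k=\Re W_k,\qquad \xi_k=\cc(k,k+1)^2,$$
and define points of the half-plane by
$$w_m=x_m+i,\qquad w_k=x_k-\xi_k/w_{k+1},\qquad y_k=\Im w_k .$$

\medskip\noindent{\it Step 1: a subsolution.}
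Put $t=\pi/((b+\delta)L)$. By \eqref{taylor}, $\rho_t:=\rho(E,\frac12+it)\ge1+cL^{-2}$. Define
$$F=\max\{\Psi_t,0\}\,1\{r\le\pi/t+R_0\}.$$
By Lemma \ref{eigen}, $F\le CLH_{1/2}$ and $F\ge\Psi_t-CLe^{-2\gamma\pi/t}F_*$. Applying $K$ to the second bound gives $KF\ge\rho_tF-n^{-c}H_{1/2}$ on $\{F>0\}$.

We also have $KF\ge cH_{1/2}$ on $\{F>0\}$. To see this, take $|w|=1$ and consider $w'=V-\xi/w$ with $\xi\in[1,2]$ and $|\Re w'|\le e^{-3R_0}$. These $(V,\xi)$ have mass at least $c$, because $f_E$ is positive. For them $r(w')\le\max\{1,r(w)-2R_0\}\le\pi/t-R_0$, so that $F(w')\ge cH_{1/2}(w')\ge cH_{1/2}(w)$. Combining the two bounds, for any fixed $c'>0$,
\be\label{sub}
(1-n^{-c'})KF-n^{-c'}H_{1/2}\ge(1+cL^{-2})F\qquad\text{on }\{F>0\}.
\ee

\medskip\noindent{\it Step 2: planting the path.}
Fix a base in $\mathcal A$ and put $\eps_1=n^{2c_1}\eps_0$. Call row $k$ {\it good} if
\begin{gather*}
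\Im W_k\le\eps_1,\qquad \frac1n\sum_i\Bigl(\sum_j|G_{ij}h_k(j)|\Bigr)^\alpha\le(n^{c_1}\eps_0)^\alpha,\\
\sum_{i,j}|h_k(i)G_{ij}h_l(j)|\le\eps_1\ \text{ for }l>k,\qquad |\cc(k,l)|\le1/n\ \text{ for }l\ge k+2 .
\end{gather*}
Given good rows $l>k$, row $k$ is good with probability at least $1-n^{-c}$. The four conditions follow, in order, from \eqref{triangle}, from \eqref{trunc} and Markov's inequality, from Lemma \ref{tails}(a), and from $\alpha<1$. None of them involves $\xi_k$. By \eqref{kolm}, the conditional expectation over row $k$ satisfies
\be\label{ellgood}
\E\bigl[|x_k|^{-\alpha};\ \pm x_k>0,\ n^{-c_1}\le|x_k|\le n^{c_1},\ \text{row $k$ is good}\bigr]\ge\ell_\pm-n^{-c}.
\ee

For $k<m$ put $q_k=\xi_k/|x_kw_{k+1}|$. Call step $k$ {\it successful} if row $k$ is good, $F(w_k)>0$, and
$$|x_k|,\ q_k\in[n^{-c_1},n^{c_1}],\qquad |q_k-1|\ge n^{-c_1}.$$
Call step $m$ successful if row $m$ is good and $|x_m|\le1$. This has probability at least $c$, and it implies $F(w_m)\ge c$. Along successful steps,
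\be\label{ranges}
n^{-2c_1}\le|w_k|\le2n^{2c_1},\qquad \xi_k\ge n^{-4c_1},\qquad y_k\ge y_*:=c\,n^{-b-\delta-2c_1}.
\ee
In this range the law of $\xi_k$ is at least $(1-n^{-c})\Lambda/n$. In the integral \eqref{scaling}, with $v=x_k$ and $w=w_{k+1}$, the excluded values of $q_k$ contribute at most
$$CL|v|^{-\alpha}H_{1/2}(w)\int_{\text{excluded}}q^{1/2}|1-q|^{-a-1/2}\Lambda(dq)\le n^{-c}|v|^{-\alpha}H_{1/2}(w).$$
So, given that the steps $l>k$ are successful, \eqref{scaling}, \eqref{ellgood} and \eqref{sub} yield
$$\E\bigl[F(w_k);\text{ step $k$ is successful}\bigr]\ge n^{-1}(1+cL^{-2})F(w_{k+1}).$$
Let $\mathcal P$ be the event that $\mathcal A$ holds and all steps are successful. Since $F(w_1)\le n^C$ on $\mathcal P$, iteration gives
\be\label{planted}
\P(\mathcal P)\ge\P(\mathcal A)\,n^{-C}e^{cL^2}n^{-(m-1)}.
\ee

\medskip\noindent{\it Step 3: the planted path can be recovered from the matrix.}
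Let $\hat\cc=\cc-i\,e_me_m^T$. Define a {\it greedy path} starting at $v_1=1$ as follows. Given $v_1,\dots,v_k$, none of which is $m$, let $\hat G$ be the resolvent at $z$ of $\hat\cc$ with these vertices removed. Let $v_{k+1}$ be the remaining vertex $j$ which strictly maximizes $|\cc(v_k,j)\hat G_{jm}|$. The path stops when it reaches $m$ or when there is a tie. We claim that on $\mathcal P$ it equals $(1,2,\dots,m)$.

Let $\GG^k$ be the inverse of the tridiagonal matrix on $\{k,\dots,m\}$ with off-diagonal entries $\cc(l,l+1)$ and diagonal entries $-x_l-i1_{\{l=m\}}$. Then $\GG^k_{kk}=-1/w_k$. From $y_k=\xi_ky_{k+1}/|w_{k+1}|^2$ and \eqref{minor} we get, by downward induction on $k$,
\be\label{tri}
|\GG^k_{kl}|=|w_k|^{-1}(y_k/y_l)^{1/2},\qquad |\GG^k_{ll'}|\le m\,(y_ly_{l'})^{-1/2}.
\ee

Now fix $k\ge2$, and let $\hat G$ be the resolvent with the vertices $1,\dots,k-1$ removed. By the Schur complement formula, its block on $\{k,\dots,m\}$ is $((\GG^k)^{-1}-\mathcal E)^{-1}$. The entries of $\mathcal E$ are $i\Im W_l$ on the diagonal and $h_l^TGh_{l'}-\cc(l,l')1_{\{|l-l'|\ge2\}}$ off the diagonal. All are at most $2\eps_1$ in modulus, and
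$$\eps_1/y_*\le Cn^{-16c_1}.$$
Conjugate by the diagonal matrix with entries $y_l^{1/2}$ and sum the Neumann series. Since $y_m=1$, this gives $|\hat G_{lm}|\le2m^2y_l^{-1/2}$ for $k\le l\le m$. Inserting this and the first formula of \eqref{tri} into the resolvent identity, we find $\hat G_{km}=(1+o(1))\GG^k_{km}$. By \eqref{ranges},
$$|\cc(k-1,k)\hat G_{km}|\ge c\,n^{-4c_1}y_*^{1/2}.$$
For a base vertex $j$ we have $\hat G_{jm}=-\sum_{l\ge k}(Gh_l)_j\hat G_{lm}$. As row $k-1$ is good, every remaining vertex $j\neq k$, whether in the base or on the path, satisfies
$$|\cc(k-1,j)\hat G_{jm}|\le2m^3\eps_1y_*^{-1/2}\le Cm^3n^{-16c_1}y_*^{1/2}.$$
This proves the claim.

\medskip\noindent{\it Step 4: counting.}
There are at least $n^{m-2}/2$ self-avoiding paths with $m$ vertices from $1$ to $m$. By exchangeability they are equally likely to be the greedy path, and these events are disjoint. So $\P(\mathcal P)\le2n^{-(m-2)}$. Comparing with \eqref{planted} completes the proof.
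\end{proof}

The Ward identity alone gives $\Sigma^2\le C/(n\eta)$. We gain a factor $\eps^2$, because a fraction $\eps$ of the vertices is resonant, and these vertices already account for the whole Ward sum.

\begin{prop}[An improved Ward bound]\label{improved}
The $(n-1)$-matrix satisfies $\E\min\{1,\Sigma^2/\eps^2\}\le n^{-c}$.
\end{prop}

\begin{proof}
We may restrict to regular $G$. If $\eps\ge(n\eta)^{-1/4}$, then $\Sigma^2/\eps^2\le n^{-c}$ by \eqref{ward2}. So assume $\eps\le(n\eta)^{-1/4}\le n^{-\delta/4}$.

Add two vertices $1,2$, with rows $h_1$ and $h$. Let $W_1,W$ be the corresponding self-energies, and let $\omega=h_1^TGh-\cc(1,2)$. The $2\times2$ block of the enlarged resolvent $\hat G$ is $-A^{-1}$, where $A$ has diagonal $(W_1,W)$ and off-diagonal entries $\omega$. Since $0\le\Im A\le2\operatorname{diag}(\Im W_1,\Im W)$,
\be\label{ratio}
\frac{|\hat G_{12}|^2}{\Im\hat G_{11}}\ge\frac{|\omega|^2}{2\bigl(|W|^2\Im W_1+|\omega|^2\Im W\bigr)} .
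\ee
By \eqref{ward} and exchangeability, the left side has mean at most $1/(n\eta)$. We will show that, given $G$,
\be\label{resonance}
\P\bigl(\Im W_1\le C\eps,\ |W|\le C\eps,\ |\omega|\ge c\Sigma\bigr)\ge c\,\eps .
\ee
On this event \eqref{ratio} is at least $c\,\eps^{-1}\min\{1,\Sigma^2/\eps^2\}$, so the proposition will follow.

Put $v=Gh_1$. Apply the second bound of Lemma \ref{tails}(a) to each row $G_j$ of $G$. The variable $\frac1n\sum_j\|G_j\|^\alpha1\{|v_j|\ge\|G_j\|\}$ is at most $\Sigma^\alpha$ and has mean at least $c\Sigma^\alpha$. Hence $\|v\|\ge c\Sigma$ with probability at least $c$. By \eqref{triangle} we may also require $\Im W_1\le C\eps$. Fix such an $h_1$. Since $\cc(1,2)$ is symmetric and independent of the rows, it is enough to show
\be\label{resonance2}
\P_h\bigl(|W|\le C\eps,\ |v^Th|\ge\|v\|/2\bigr)\ge c\,\eps .
\ee

Let $R$ be a large constant. By Lemma \ref{tails}(a), \eqref{triangle} and \eqref{kolm}, there is a sign $\varsigma=\pm1$ such that, with probability at least $c$,
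$$|v^Th|\ge\|v\|,\qquad 2/R\le\varsigma\Re W\le R/2,\qquad \Im W\le R\eps/4,\qquad \sum_jp_j\le R .$$
Let $J$ be the set of indices $l$ with
$$\varsigma\Re G_{ll}<0,\qquad \Im G_{ll}\le R\eps|G_{ll}|,\qquad |v_l|^\alpha\le n^{1/2}\|v\|^\alpha .$$
Give the index $l$ the weight $|G_{ll}|^a/n$. The indices violating the second condition have total weight at most $R^{-a}$. Those violating the third have total weight at most $n^{-1/2}\eta^{-a}=o(1)$. Since $Y_*$ is interior to $\SS$, both signs of $\Re G_{ll}$ carry weight bounded below. So $J$ has weight at least $c$ if $R$ is large.

Fix $l\in J$, and let $h'$ and $W'$ be obtained by setting $h_l=0$. With probability $1-o(1)$, each of $p_l$, $|v_lh_l|/\|v\|$ and $|(Gh')_l|/|G_{ll}|^{1/2}$ is at most $n^{-c}$; for the last one use \eqref{ward2}. So with probability at least $c$,
\begin{gather*}
|v^Th'|\ge\|v\|/2,\qquad 1/R\le\varsigma\Re W'\le R,\qquad \Im W'\le R\eps,\\
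\sum_{j\ne l}p_j\le R,\qquad |(Gh')_l|\le n^{-c}|G_{ll}|^{1/2}.
\end{gather*}
Given such an $h'$, choose the sign of $h_l$ so that $|v^Th|\ge|v^Th'|$. In the variable $x=|h_l||G_{ll}|^{1/2}$, the function $\varsigma\Re W$ is a quadratic polynomial of the form $\varsigma\Re W'+o(1)x-(1+o(1))x^2$. Thus $|\Re W|\le\eps$ on an interval of length $c\eps$ inside $[\frac12R^{-1/2},2R^{1/2}]$. On this interval $\Im W\le2\Im W'+2x^2R\eps\le C\eps$. By \eqref{density}, $h_l$ has the chosen sign and puts $x$ in this interval with probability at least $c\,\eps|G_{ll}|^a/n$.

The resulting rows $h$ satisfy $p_l\ge1/(4R)$ and $\sum_jp_j\le5R$, so each arises from at most $20R^2$ indices $l$. Summing over $l\in J$ proves \eqref{resonance2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvent}(ii)]
The claim is trivial for $b=1$, so let $b<1$. We view the first row of $\cc_n$ as a row $h$ added to the $(n-1)$-matrix, whose resolvent we call $G$ in this proof. By Propositions \ref{local}, \ref{paths} and \ref{improved}, with probability at least $1-n^{-c}$ the resolvent $G$ is regular and
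\be\label{goodbase}
\eps\ge n^{-b-2\delta},\qquad \Sigma\le n^{-c}\eps .
\ee
By Lemmas \ref{Mlower} and \ref{wegner}, the complementary event contributes at most $L^Cn^{-c}$ to the expectation in (ii).

Assume \eqref{goodbase}. Then $\Im W_0\ge L^{-C}\eps$ with overwhelming probability. This is clear if $\eta^a\ge\eps^a/2$, and otherwise it follows from Lemma \ref{tails}(b) with $v_j=(\Im G_{jj})^{1/2}$. By Lemma \ref{tails}(c), $T\le n^{-c}\eps$ with probability at least $1-n^{-c}$. Both $\Im W_0$ and $T$ are determined by $\DD$ up to a factor $4$. So outside an event $\mathcal B\in\DD$ of probability at most $n^{-c}$,
$$\Im W\ge\Im W_0-T\ge n^{-b-3\delta},\qquad\text{and hence}\qquad \Im(-1/W)\le n^{b+3\delta}.$$
Finally $\E_h[|W|^{-1};\mathcal B]\le L^Cn^{-c}$ by Lemma \ref{wegner}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proofs}

Theorem \ref{resolvent} is now established, and it remains to pass to eigenvectors. Let $G$ again be the resolvent of $\cc_n$, let $S=\frac1n\operatorname{tr}G$, and let $(\lambda_k,u_k)$ be the eigenpairs. The spectral theorem gives
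\be\label{spectral}
\sum_{k:\,|\lambda_k-E|\le\eta}u_k(j)^2\le2\eta\,\Im G_{jj}(E+i\eta).
\ee
By \eqref{minor} we have $|S-S^{(1)}|\le C/(n\eta)$. So Lemmas \ref{Mlower} and \ref{wegner}, applied twice, give
\be\label{second}
\E(\Im S)^2\le\E\bigl[\Im G_{11}\,(\Im S^{(1)}+1)\bigr]\le L^C .
\ee

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\delta$ is small. We prove \eqref{mainbound} with $6\delta$ in place of $\delta$, which is enough. In each part we choose at most $1/\eta$ points $E_i$ in the window, and assign every eigenvalue under consideration to a point $E_i$ within distance $\eta$.

\medskip\noindent{\it The second inequality in \eqref{mainbound}.}
Split the window into a bounded number of intervals, on each of which $b_0\le b\le b_0+\delta$ for some $b_0$. On such an interval take $\eta=n^{-b_0+\delta}$ and
$$J_i=\{j:\Im G_{jj}(E_i+i\eta)\ge n^{-\delta}/\eta\}.$$
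By \eqref{spectral} and Theorem \ref{resolvent}(i), the eigenvectors assigned to $E_i$ have expected total mass outside $J_i$ at most
$$2n\eta\,\E\bigl[\Im G_{11};\Im G_{11}<n^{-\delta}/\eta\bigr]\le2n\eta\,(n^{-\delta}/\eta)^{1/2}L^C\eta^{1/2}\le L^Cn^{1-\delta/2}\eta .$$
The sum over $i$ is at most $L^Cn^{1-\delta/2}$. By Markov's inequality, with probability at least $1-n^{-c}$, all but $n^{1-c}$ of the eigenvectors have mass at most $n^{-c}$ outside their set $J_i$.

Next, $|J_i|\le n^{1+\delta}\eta\,\Im S(E_i+i\eta)$. By \eqref{spectral} and \eqref{second}, the expected number of eigenvalues assigned to points with $\Im S>n^\delta$ is at most $L^Cn^{1-\delta}$. For all other points, $|J_i|\le n^{1-b_0+3\delta}\le n^{D+4\delta}$.

\medskip\noindent{\it The first inequality in \eqref{mainbound}.}
Take $\eta=n^{-1+\delta}$ and
$$J_i'=\{j:\Im G_{jj}(E_i+i\eta)>n^{b(E_i)+3\delta}\}.$$
By \eqref{spectral} and Theorem \ref{resolvent}(ii), the expected total mass that the eigenvectors put on their sets $J_i'$ is at most $2n^{1-c}$. So with probability at least $1-n^{-c}$, after decreasing $c$, all but $n^{1-c}$ of them have mass at most $n^{-c}$ there. Off $J_i'$, \eqref{spectral} gives $u_k(j)^2\le2n^{-1+b(E_i)+4\delta}\le n^{-D+5\delta}$. Any $n^{D-6\delta}$ coordinates therefore carry mass at most $n^{-c}+n^{-\delta}$.

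\medskip\noindent{\it The number of eigenvalues.}
Take $\eta=n^{-a/8}$, and enlarge $\tau_0$ as needed. For a regular minor, $\E_h\Im(-1/W_0)$ is $\pi$ times the density of $\hat V$ at $0$, so it equals $\pi f_E(0)+o(1)$. Also $|1/W-1/W_0|\le\min\{T/\eta^2,2/\eta\}$, which has mean $o(1)$ by Lemma \ref{tails}(c) with $u=n^{-1/4}$. Hence $\E\Im S=\pi f_{E_c}(0)+o(1)$ uniformly in the window.

Let $I$ be a subinterval of the window. By the concentration inequality of \cite{GL}, stated as Lemma 5.1 in \cite{Jung}, $\int_I\Im S\,dE$ is within $n^{-1/4}$ of its mean with overwhelming probability. Enlarging and shrinking $I$ by $\sqrt\eta$, such integrals divided by $\pi$ bound the fraction of eigenvalues in $I$ from above and below, up to $O(\sqrt\eta)$. The claim follows.
\end{proof}

\appendix
\section{Some additional tools}

\paragraph{Resolvent identities.}
If $G$ is the resolvent of a real symmetric matrix at $E+i\eta$, then the Ward identity states that
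\be\label{ward}
\sum_l|G_{jl}|^2=\Im G_{jj}/\eta .
\ee
For $j,k\ne l$, the Schur complement formula and \eqref{ward} give
\be\label{minor}
G^{(l)}_{jk}=G_{jk}-\frac{G_{jl}G_{lk}}{G_{ll}},\qquad\text{and hence}\qquad\sum_{j\ne l}|G_{jj}-G^{(l)}_{jj}|\le\frac1\eta .
\ee
The first identity in \eqref{minor} holds for the inverse of any matrix, provided the minor is invertible.

\paragraph{Nondegeneracy of the mobility edge.}
We use the following moment inequality \cite{KPB}. If $w$ is an integrable log-concave function on $(0,\infty)$ and $I_k=\int u^kw(u)\,du$, then $I_k/k!$ is log-concave in $k$. In particular,
\be\label{kpb}
I_0I_2\le2I_1^2,\qquad I_1I_3\le\tfrac32I_2^2 .
\ee

\begin{proof}[Proof of Proposition \ref{edge}]
By \eqref{Phiprime} and Lemma \ref{fixed}, $\ell_\pm$ are positive and analytic in $E$. So $\rho$ is analytic. It is symmetric in $s$ because $\mathsf K(E,1-s)=\mathsf K(E,s)^T$. Explicitly,
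$$\frac{2\rho}{a}=B_s(\ell_++\ell_-)+\Bigl[B_s^2(\ell_+-\ell_-)^2+4A_sA_{1-s}(\ell_+^2+\ell_-^2)+4(A_s^2+A_{1-s}^2)\ell_+\ell_-\Bigr]^{1/2}.$$
Beta integrals are log-convex in $s$, so each term in the bracket is smallest at $s=1/2$. Since $\partial_s^2B_s>0$, we get $\partial_s^2\rho>0$ at $s=1/2$.

We turn to the dependence on $E$. Let $x$ be as in \eqref{phi} with $Y=Y_*$, and put
$$g=-\Phi'(Y_*)=-\frac{x\phi'(x)}{\phi(x)},\qquad \varsigma=\sin\pi a,\qquad \kappa=\frac{\pi\,\Gamma(1+a)}{\Gamma(\frac12+a)^2\,\Gamma(1-a)} .$$
The function $\log\kappa$ is concave in $a$, because the trigamma function decreases. It equals $0$ at $a=0$ and $\log(\pi/2)$ at $a=1/2$. So $\kappa\ge1$. By \eqref{Phiprime},
$$g=\frac{\Gamma(1-a)\Gamma(2a)}{\Gamma(a)}\bigl(e^{i\pi a}\ell_++e^{-i\pi a}\ell_-\bigr),$$
and in particular $|\arg g|\le\pi a$. Using $B_{1/2}=2\varsigma A_{1/2}$, one finds that $\det\mathsf K(E,\frac12)<0$ and
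\be\label{circle}
\cos^2(\pi a)\,\det\bigl(I-\mathsf K(E,\tfrac12)\bigr)=1-|\kappa g+\varsigma|^2 .
\ee
The second eigenvalue of $\mathsf K(E,\frac12)$ is negative. So $\rho(E,\frac12)-1$ is $|\kappa g+\varsigma|^2-1$ times a positive analytic function.

As $E\to\infty$ we have $x\to0$ and $g\to0$. At $E=0$, \eqref{gamma} shows that $\Phi(Y)$ is a positive multiple of $1/Y$. It then follows from \eqref{stability} that $g\to1$ as $E\to0$. Thus $E_c$ exists.

For $E\ge E_c$ we have $|\kappa g+\varsigma|\le1$. Together with $|\arg g|\le\pi a$ and $\kappa\ge1$, this gives
\be\label{gbound}
|g|\le\frac{\cos\pi a}{1+\varsigma},\qquad\text{and so}\qquad(\varsigma|g|)^2\le\frac{\varsigma}{4(1+\varsigma)}\le\frac18 .
\ee
Apply \eqref{kpb} to $w(u)=e^{-u^{1/a}-u\Re x}$, and put $\omega=(I_1/I_0)\Im x$. The probability density proportional to $uw(u)$ has variance at most $2(I_1/I_0)^2$. Therefore $|\phi'(x)|\ge(1-\omega^2)I_1$. Also $|\phi(x)|\le I_0$ and $0\le\Im x\le\varsigma|x|$. Hence
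$$\omega(1-\omega^2)\le\varsigma|g| .$$
By \eqref{gbound} this excludes $\omega=1/2$. Since $\omega\to0$ as $E\to\infty$, we have $\omega<1/2$ on $[E_c,\infty)$. Thus $\omega\le\frac43\varsigma|g|$, and \eqref{gbound} gives
$$(1-\omega^2)^2\ge1-2\omega^2>\frac1{1+\varsigma} .$$

Let $\chi=(\phi\phi''-\phi'^2)/\phi'^2$, evaluated at $x$. Its numerator equals
$$\frac12\iint(u-u')^2e^{-u^{1/a}-u'^{1/a}-x(u+u')}\,du\,du',$$
which has modulus at most $I_0I_2-I_1^2\le I_1^2$. So $|\chi|<1+\varsigma$, and $|\chi g|<\cos\pi a$ by \eqref{gbound}.

The fixed point equation says that $x/\phi(x)$ is a constant multiple of $E^{-2a}$. Hence $d\log x/d\log E=-2a/(1+g)$. Moreover $x\,dg/dx=g(1-\chi g)$. Therefore
$$\frac{d\log(\kappa g+\varsigma)}{d\log E}=-2a\kappa\,\frac{g}{(1+g)(\kappa g+\varsigma)}\,(1-\chi g).$$
The arguments of $1+g$ and $\kappa g+\varsigma$ lie between $0$ and $\arg g$. So the fraction has argument in $[-\pi a,\pi a]$. As $|\chi g|<\cos\pi a$, the right side has strictly negative real part. By \eqref{circle}, $\partial_E\rho<0$ at $(E_c,\frac12)$.
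\end{proof}

\end{document}
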